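\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\R{\mathbb R}\def\Z{\mathbb Z}\def\P{\mathbb P}\def\E{\mathbb E}
\def\e{\epsilon}\def\g{\gamma}\def\G{\Gamma}\def\s{\sigma}
\def\l{\lambda}\def\L{\Lambda}\def\v{\varphi}\def\k{\kappa}
\def\<{\langle}\def\>{\rangle}
\def\sG{\mathsf G}\def\sB{\mathsf B}\def\sX{\mathsf X}\def\sY{\mathsf Y}
\def\sZ{\mathsf Z}\def\sR{\mathsf R}\def\fB{\mathfrak B}
\DeclareMathOperator{\Lip}{Lip}
\newenvironment{claim}[1]{\par\medskip\noindent{\bf #1}\ \it}{\par\medskip}
\def\step#1{\par\smallskip\noindent{\bf\textparagraph#1}\ \ }

\begin{document}

\title{Geodesic flows of infinite volume are Brownian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the geodesic flow of a complete hyperbolic manifold is isomorphic, as a measure preserving flow, to the time shift of Brownian motion on that manifold if and only if the volume is infinite. For recurrent manifolds of infinite volume, the isomorphism class is determined by a return function of the heat semigroup, taken modulo integrable functions. In particular, the geodesic flow on any $\Z^d$-cover of a compact hyperbolic manifold is isomorphic to a Brownian motion in $\R^d$. The proof ties both processes down to the same renewal process.
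\end{abstract}
\maketitle

\section*{\S0 Introduction}

A {\it flow} is a measurable, measure preserving action of $\R$ on a standard $\s$-finite measure space. Factor maps and isomorphisms ($\cong$) commute with the actions and carry one measure exactly to the other. No change of time is allowed.

\subsection*{Geodesic flows and Brownian flows}

Let $M=\G\backslash\mathbb H^{n+1}$ ($n\ge1$) be a complete, connected manifold of curvature $-1$. Its {\it geodesic flow} is $\sG_M=(T^1M,m,\Phi)$, where the Liouville measure $m$ is normalized to project onto the volume of $M$.

Now let $M$ be any complete, connected, stochastically complete Riemannian manifold and let $\k>0$. The {\it Brownian flow} $\sB^\k_M$ is the time shift on $C(\R,M)$. Under its invariant measure, $\omega(0)$ is distributed according to volume and, given $\omega(0)$, the past and future are independent diffusions with generator $\k\Delta$.

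For hyperbolic $M$ we write $\sB_M:=\sB_M^{1/n}$. At this speed, lifted Brownian paths escape to infinity at rate one, as geodesics do.

\subsection*{Recurrence, distributional limits and mixing}

The flows $\sG_M$ and $\sB_M$ are known to have much in common. By the theorem of Hopf, Tsuji and Sullivan (\cite{Su1,Su2}), both are conservative and ergodic when Brownian motion on $M$ is recurrent, and both are totally dissipative otherwise.

Aaronson and Sullivan \cite{ASu} proved rational ergodicity of the conservative geodesic flows of surfaces and identified their asymptotic types. On recurrent abelian covers of compact surfaces, the geodesic flow is rationally weakly mixing (\cite{AN}) and locally mixing (\cite{OP}).

Aaronson and Sera \cite{AS} (see also \cite{AS2}) showed that, on a cyclic cover, its tied-down occupation times converge in a strong Ces\`aro sense to the local time of the Brownian bridge. They obtain this from local limit theorems, which let the returns of the flow imitate a renewal process.

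These results concern isomorphism invariants. We ask whether the flows themselves are the same.

\subsection*{Isomorphism}

In finite volume, $\sG_M$ is a Bernoulli flow (\cite{OW}), as is $\sB_M$ (c.f. \cite{OS}), but entropy distinguishes them.

In infinite measure, the closest earlier work known to us is that of Aaronson and Keane \cite{AK} and of Aaronson, Liggett and Picco \cite{ALP}. They proved isomorphism theorems for the Markov shifts of recurrent random walks by comparing renewal sequences. Zweim\"uller \cite{Zw} showed that certain non-Markov transformations have common extensions with Markov shifts.

We know of no earlier isomorphism theorem for a conservative geodesic flow of infinite measure. The new difficulty is that the position along a geodesic is never randomized, so that the return times to a geometric section have no evident renewal structure.

\subsection*{Return functions}

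Let $\chi\ge0$ be a smooth, compactly supported function on $M$ with integral $1$. We call
$$v(t):=\<e^{t\k\Delta}\chi,\chi\>_{L^2(M)}\qquad(t\ge0)$$
a {\it return function} of $\sB^\k_M$. The return functions of $\sG_M$ are by definition those of $\sB_M$. The manifold is recurrent iff $\int_0^\infty v\,dt=\infty$.

\subsection*{Bernoulli extensions}

We use two results on ergodic automorphisms $T$ of standard probability spaces. Entropies may be infinite. Say that $T$ is {\it relatively Bernoulli} over a factor $\mathcal F$ if it is isomorphic, over $\mathcal F$, to the product of $\mathcal F$ with a (possibly trivial) Bernoulli shift.

\begin{claim}{Thouvenot's theorem {\rm(\cite{Th1,Th2}, see also \cite{Ki})}}
$T$ is relatively Bernoulli over $\mathcal F$ in each of the following cases:

{\rm(i)} $T$ is a factor, over $\mathcal F$, of a relatively Bernoulli extension of $\mathcal F$;

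{\rm(ii)} $T$ is generated by $\mathcal F$ and an increasing sequence of finite partitions, each very weak Bernoulli relative to $\mathcal F$.
\end{claim}

\begin{claim}{Austin's theorem {\rm(\cite[Theorem A]{Au})}}
For each factor $\mathcal F$ of $T$ and $\e>0$, there is a factor $\mathcal F'\supset\mathcal F$, of relative entropy less than $\e$ over $\mathcal F$, over which $T$ is relatively Bernoulli.
\end{claim}

Let $\mathsf W$ be the translation flow of the unit Poisson process on $\R\times\R_+$, and set $\sX^\sharp:=\sX\times\mathsf W$. Call an extension of flows $\sY\to\sX$ {\it Bernoulli} if $\sY$ is a factor of $\sX^\sharp$ over $\sX$ (c.f. \cite{Me}).

A conservative, ergodic flow $\sX$ is the suspension of a finite measure preserving, ergodic $T$ (\cite{Kr}). The flow $\sX^\sharp$ is then the suspension, under the same ceiling, of the product of $T$ with the Bernoulli shift of infinite entropy. Consequently:
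\begin{itemize}
\item $\sX^\sharp$ is conservative and ergodic, and $\sX^{\sharp\sharp}\cong\sX^\sharp$ over $\sX$;
\item an extension obtained by conditionally independent choices between successive visits to a section is Bernoulli;
\item compositions of Bernoulli extensions are Bernoulli.
\end{itemize}
By Thouvenot's theorem (i) and Ornstein's isomorphism theorem,
\begin{equation}\tag{$\sharp$}\label{sharp}
\sY\to\sX\ \text{Bernoulli}\quad\Longrightarrow\quad\sY^\sharp\cong\sX^\sharp .
\end{equation}

\section*{\S1 Results \& examples}

\subsection*{Geodesic flow and Brownian motion}

\begin{claim}{Theorem A}
Let $M$ be a complete, connected hyperbolic manifold of dimension at least $2$. Then
$$\sG_M\cong\sB_M\quad\iff\quad\mathrm{vol}(M)=\infty .$$
\end{claim}

Nothing is assumed about the fundamental group, the injectivity radius, or regular variation of the return function. We deduce Theorem A in \S2 from the next result, which compares different manifolds.

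\begin{claim}{Theorem B}
Let each of $\sX_1,\sX_2$ be the geodesic flow of a recurrent hyperbolic manifold of infinite volume, or a Brownian flow of a recurrent Riemannian manifold of infinite volume. Suppose that they have return functions $v_1,v_2$ with
$$\int_0^\infty|v_1(t)-v_2(t)|\,dt<\infty .$$
Then $\sX_1\cong\sX_2$. Moreover, both are isomorphic to the suspension of a Bernoulli shift under a ceiling which depends on one coordinate.
\end{claim}

Thus every conservative hyperbolic geodesic flow of infinite volume has a section whose return times are exactly independent and identically distributed.

\subsection*{Examples: Abelian covers}

\begin{claim}{Corollary C}
Let $M$ be a connected $\Z^d$-cover {\rm($d\ge1$)} of a compact hyperbolic manifold. Then $\sG_M\cong\sB^\k_{\R^d}$ for some $\k>0$.
\end{claim}

\begin{proof}
Decomposing under the characters $\theta$ of the deck group gives
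$$v(t)=\int_{|\theta|<\theta_0}e^{-t\l(\theta)}w(\theta)\,d\theta+O(e^{-ct}).$$
Here $\l$ and $w$ are smooth and even, $w(0)>0$, and $\l$ has a nondegenerate minimum $\l(0)=0$ (see \cite{KS}). Hence, for a suitable $\k$,
$$v(t)=(4\pi\k t)^{-d/2}+O(t^{-d/2-1}).$$
The return functions of $\sB^\k_{\R^d}$ have the same expansion. Apply Theorem B if $d\le2$ and Lemma 2.1 below if $d\ge3$.
\end{proof}

By Brownian scaling, the geodesic flows of any two $\Z^d$-covers, of any dimensions, are isomorphic after multiplying one of the measures by a constant. Each is also self-similar:
$$(T^1M,m,(\Phi_{ct})_t)\cong(T^1M,c^{d/2}m,(\Phi_t)_t)\qquad\forall\ c>0.$$
In finite volume, entropy forbids such a relation.

For $d=1$, Corollary C accounts for the Brownian bridge in \cite{AS}: the occupation times of the geodesic flow are those of the shift of a linear Brownian motion.

\subsection*{Plan of the proof of Theorem B}

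In \S3 we show that $\sX_i\cong\sX_i^\sharp$, so that independent noise may be added freely. In \S4 we add noise along horospheres, which makes the geodesic flow a Markov process. Horospherical diffusions were used by Le Jan \cite{LJ} to prove central limit theorems.

In \S5 we mark the paths of the two Markov processes so that the marks form renewal processes with the same lifetime distribution. The construction is a damped version of the filling scheme (see \cite{Ro}). In \S6 we show that each marked process is a Bernoulli extension both of its marks and of its path.

Throughout, $C$ denotes a constant which may change from line to line.

\section*{\S2 Proof of Theorem A}

If $\mathrm{vol}(M)<\infty$, then $\sG_M$ has finite entropy. The entropy of $\sB_M$ is infinite, because the law of $\omega(1)$ given the past is non-atomic. So the flows are not isomorphic.

If $M$ is recurrent and of infinite volume, Theorem B applies with $v_1=v_2$. The remaining case is

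\begin{claim}{Lemma 2.1}
Let $M$ be transient. Then $\sB^\k_M$, and also $\sG_M$ if $M$ is hyperbolic, is isomorphic to horizontal translation on $(\R^2,\mathrm{Leb})$.
\end{claim}

\begin{proof}
The flow is totally dissipative, so it is translation on $(\R\times\Omega,\mathrm{Leb}\times\mu)$ for some non-atomic $\mu$. We must show that $\mu(\Omega)=\infty$.

Let $\v\ge0$ be a function on $M$, regarded as a function on the space of the flow, and let $\mathcal G$ be the Green operator of $\k\Delta$ (with $\k=1/n$ for $\sG_M$). By Cauchy--Schwarz,
$$\Big(\int\v\Big)^2\le\mu(\Omega)\int_\Omega\Big(\int_\R\v\,dt\Big)^2d\mu\le C\mu(\Omega)\big(\<\mathcal G\v,\v\>+\|\v\|_2^2\big).$$
Indeed, the middle integral is the integral over $\R$ of the correlation function of $\v$. For $\sB^\k_M$ it equals $2\<\mathcal G\v,\v\>$. For $\sG_M$, the times $|t|\le1$ contribute at most $2\|\v\|_2^2$. The other times give an operator whose kernel on $\mathbb H^{n+1}$ is a multiple of $1_{[d\ge1]}\sinh^{-n}d$, and this is dominated by the Green function.

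Take $\v=e^{\k\Delta}\eta$, where $\eta$ is the equilibrium measure of a compact set $F$. Then $\int\v=\mathrm{cap}(F)$, while $\<\mathcal G\v,\v\>$ and $\|\v\|_2^2$ are at most $\<\mathcal G\eta,\eta\>=\mathrm{cap}(F)$. So $\mu(\Omega)\ge\mathrm{cap}(F)/C$.

These capacities are unbounded as $F\uparrow M$. Otherwise the gradients of the equilibrium potentials would tend weakly to $0$. Convex combinations of the potentials would then have arbitrarily small energy, contradicting transience.
\end{proof}

\section*{\S3 Absorption of noise}

\begin{claim}{Proposition 3.1}
Each flow $\sX$ in Theorem B satisfies $\sX\cong\sX^\sharp$.
\end{claim}

\begin{proof}[Proof for Brownian flows]
Fix two small concentric balls, and consider the times at which the path first hits the inner ball after leaving the outer one. Let $\sY$ be the factor recording these times and the positions at them. Given $\sY$, the intervening pieces of path are independent with non-atomic laws. So $\sX\cong\sY^\sharp\cong\sY^{\sharp\sharp}\cong\sX^\sharp$.
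\end{proof}

\begin{proof}[Proof for geodesic flows]
Let $S\subset T^1M$ be a small compact smooth transversal, with a lift $\widetilde S$ which the endpoint map $x\mapsto(x^-,x^+)$ identifies with a product of two cubes. The normalized flux measure $\mu$ on $S$ has a smooth positive density in these coordinates.

Let $T$ and $\v$ be the first return map and return time. Then $\inf\v>0$, and $\int\v\,d\mu=\infty$ by Kac's formula. Define $\g_0:S\to\G$ by $\Phi_{\v(x)}\widetilde x\in\g_0(x)\widetilde S$. Fix $o\in\mathbb H^{n+1}$ and put
$$\g_i:=\g_0\circ T^i,\qquad L_i:=\lceil d(o,\g_io)\rceil .$$
Then $|L_0-\v|\le C$. The size of shadows gives $\mu([\g_0=\g])\le Ce^{-nd(o,\g o)}$.

\step1 {\it $H(\g_0|L_0)=\infty$.}

Let $\pi_l:=\mu([L_0=l])$. The conditional entropy of $\g_0$ on $[L_0=l]$ is at least $nl+\log\pi_l-C$. This is at least $nl/2-C$ if $\pi_l\ge e^{-nl/2}$. The other values of $l$ contribute a finite amount to the divergent series $\sum l\pi_l$, and the claim follows.

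\step2 {\it The mutual information $I$ of $(\g_i)_{i<0}$ and $(\g_i)_{i\ge0}$ is finite.}

Suppose that $x,y\in\widetilde S$, that $x^+=y^+$, and that $x^-,y^-$ lie in one dyadic cube of generation $k$. After a shift of time, their forward orbits are within $C_02^{-k}e^{-t}$ of each other at time $t$. The symmetric statement holds for backward orbits.

Let $k(x)$ be the least $k\ge0$ with
$$d(\Phi_tx,\partial S)>2C_02^{-k}e^{-|t|}\qquad\forall\ t\in\R .$$
The points coming within $\e$ of $\partial S$ in a given unit interval of time have Liouville measure $O(\e)$. Summing over intervals, $\mu([k>j])\le C2^{-j}$. Hence the variable $\zeta$, consisting of $k(x)$ and the two cubes of generation $k(x)$ which contain $x^\pm$, has finite entropy.

As $x^-$ moves within its cube with $x^+$ fixed, the forward orbit never meets $\partial S$. It therefore crosses the same translates of $\widetilde S$ in the same order. So $(\g_i)_{i\ge0}$ is a function of $(x^+,\zeta)$, and likewise $(\g_i)_{i<0}$ is a function of $(x^-,\zeta)$. Thus $I\le I(x^-;x^+)+2H(\zeta)<\infty$.

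\step3 {\it $T$ has infinite entropy relative to the process $L=(L_i)$.}

Let $\xi_0$ be a finite valued function of $\g_0$, generating the process $\xi$, and let $R\in\mathbb N$. The entropy rate of $(\xi,L\wedge R)$ is at least $H(\xi_0,L_0\wedge R)-I$. That of $L\wedge R$ is at most $H(L_0\wedge R)$. So
$$h(\xi\,|\,L\wedge R)\ge H(\xi_0|L_0)-I .$$
Let $R\to\infty$, then refine $\xi_0$ and use the first step.

\step4 {\it Changing the ceiling} (c.f. \cite{Ru}).

Choose $S=S_0\supset S_1\supset\dots$ with $\mu(S_k)=2^{-k}$, and fix $0<\e<\inf\v$. We move the points of $S$ along orbits in stages $k=1,2,\dots$.

At stage $k$, divide the visits of an orbit to $S$ into stretches beginning at the visits to $S_{k-1}$. Leave fixed the stretches beginning in $S_k$. Translate each of the following ones in turn by an amount in $[0,\e2^{-k})$, so that the gap preceding it becomes a multiple of $\e2^{-k}$. Later stages do not alter these gaps, and each point moves by less than $\e$ in all.

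Thus $\sG_M$ is the suspension of $T$ under a ceiling $\v'$ with $|\v'-L_0|\le C$ and
$$\v'\in\e2^{-k}\Z\quad\text{on}\quad T^{-1}(S_{k-1}\setminus S_k).$$
On this set, $\v'$ takes at most $C2^k$ values for each value of $L_0$. So $\v'$ is determined by $L_0$ and a partition of finite entropy. By the third step, $T$ has infinite entropy relative to the factor generated by $\v'$.

By Austin's theorem, $T$ is the product of a factor in which $\v'$ is measurable with a Bernoulli shift of infinite entropy. Hence $\sG_M\cong\sY^\sharp$ for some flow $\sY$, and $\sG_M\cong\sG_M^\sharp$.
\end{proof}

\section*{\S4 The horospherical diffusion}

In this section $M$ is hyperbolic, recurrent and of infinite volume.

Let $G=\mathrm{Isom}(\mathbb H^{n+1})$, so that $M=\G\backslash G/K$ and $T^1M=\G\backslash G/K_0$ with $K\cong O(n+1)$ and $K_0\cong O(n)$. Choose the standard elements $X,U_i,V_i$ ($1\le i\le n$) of the Lie algebra, with
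$$[X,U_i]=-U_i,\qquad[X,V_i]=V_i,\qquad[V_i,U_i]=2X .$$
The geodesic flow is right multiplication by $a_t:=\exp tX$. The unstable horospheres are the orbits of $n_u:=\exp\sum u_iU_i$, and $n_ua_t=a_tn_{e^tu}$.

\subsection*{The process}

Let $O$ be the stationary Ornstein--Uhlenbeck process in $\R^n$ with covariance $e^{-|t|}\mathrm{Id}$. Let $x\in\G\backslash G$ be independent of $O$ and distributed according to Haar measure. Put
$$Z_t:=xa_tn_{O_t}=Z_0\,n_{e^{-t}O_t-O_0}\,a_t .$$
The process $e^{-t}O_t$ has independent increments, and those before time $s$ are independent of $O_s$. So $Z$ projects to a stationary Markov process on $T^1M$, still denoted $Z$, with invariant measure $m$ and semigroup
$$P_t\v(z)=\int_{\R^n}\v(zn_ua_t)\mathcal N_t(u)\,du .$$
Here $\mathcal N_t$ is the centred Gaussian density with covariance $(1-e^{-2t})\mathrm{Id}$.

Let $\P_z$ be the law of the forward path from $z$. It is realized by taking $O$ stationary and $x=zn_{-O_0}$. Under $\P_z$,
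\begin{equation}\tag{$\clubsuit$}\label{indep}
O_s\ \text{is standard Gaussian and independent of}\ (Z_r)_{0\le r\le s}.
\end{equation}

Let $\sZ$ be the shift flow of the stationary process. Since $Z_ta_{-t}\to x$ as $t\to\infty$, it extends $\sG_M$. Given the geodesic, $O$ is an Ornstein--Uhlenbeck process in its parallel normal bundle, which can be sampled from white noise in a Borel frame field. So $\sZ\to\sG_M$ is a Bernoulli extension.

\begin{claim}{Lemma 4.1}
For small $\e$ and $d(z,z')\le\e$, there is a coupling $\P$ of $\P_z$ and $\P_{z'}$ such that, outside an event of probability $\e^{1/2}$,
$$1\wedge d(Z_t,Z'_t)\le\e^{1/2}\big(1+|O_t|\wedge|O'_t|\big)^2\qquad\forall\ t\ge0 .$$
\end{claim}

\begin{proof}
Choose frames with $z'=zg$ and $d(g,1)\le C\e$, and let $R:=\e^{-1/10}$. For $|u|\le R$, the map $u\mapsto n_ugn_{-u}$ is $CR^2\e$-close to the constant $1$ in $C^1$. Hence
$$n_ug=g'n_{u'},$$
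where $g'$ lies in the weak stable subgroup within $CR^2\e$ of $1$, and $u\mapsto u'$ is $CR^2\e$-close to the identity in $C^1$.

This map changes the Gaussian measure on the ball by a factor $1+O(R^3\e)$. So we may couple $O_0$ and $O_0'$ in such a way that $|O_0|\le R$ and $O'_0=u'(O_0)$, outside an event of probability $\e^{1/2}$. Drive $O$ and $O'$ by the same noise thereafter, so that $O'_t-O_t=e^{-t}(O_0'-O_0)$. Then $x'=xg'$ and
$$Z'_t=Z_t\,n_{-O_t}(a_{-t}g'a_t)n_{O_t}\,n_{O'_t-O_t}.$$
Since $a_{-t}g'a_t$ stays within $CR^2\e$ of $1$ for $t\ge0$, the estimate follows.
\end{proof}

\subsection*{Low frequencies}

Let $\pi$ be the right regular representation on $L^2(\G\backslash G)$, and let $\|\cdot\|_r$ be its Sobolev norms. The Casimir operator $\Omega$ is self-adjoint and commutes with $\pi$. It equals $X^2+nX+\sum U_iV_i$ on $K_0$-invariant functions, and $\Delta$ on $K$-invariant ones.

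On the spectral subspace where $-\Omega\le\frac14(n-\frac14)$, define $\L\le\frac14$ by
$$-\Omega=\L(n-\L).$$
Let $\mathcal H_{\rm low}$ be the spectral subspace where $0\le\L\le\frac14$. The next lemma uses the Casimir differential equation, as in \cite{Ra,Bu}.

\begin{claim}{Lemma 4.2}
There is a linear map $\fB$ from the $K_0$-invariant smooth vectors into $\mathcal H_{\rm low}$, commuting with bounded functions of $\Omega$, such that for each $r$:

{\rm(i)} $\|\fB\v\|_r\le C\|\v\|_{r+2}$, and for $t\ge1$,
$$\|P_t\v-e^{-t\L}\fB\v\|_r\le Ce^{-t/5}\|\v\|_{r+2};$$

{\rm(ii)} if $\psi\in\mathcal H_{\rm low}$ is $K$-invariant and $W$ is in the Lie algebra, then
$$\|\fB\psi-\psi\|_r+\|W\psi\|_r\le C\|\L^{1/2}\psi\|_0 .$$
\end{claim}

\begin{proof}
For a Schwartz function $\theta$ on $\R^n$, write $\pi(\theta):=\int\theta(u)\pi(n_u)du$. The operators $\pi(\theta)\pi(a_t)$, $t\ge0$, are uniformly bounded for $\|\cdot\|_r$ in terms of a Schwartz seminorm of $\theta$. To see this, commute a derivative past $\pi(n_u)$, which produces coefficients polynomial in $u$. Its $U_i$-components are integrated by parts, and the others pass through $\pi(a_t)$ with a factor at most $1$.

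In particular, $y(t):=\pi(\mathcal N_\infty)\pi(a_t)\v$ is bounded and differs from $P_t\v$ by $O(e^{-2t}\|\v\|_r)$ for $t\ge1$. Since $\pi(a_t)U_i=e^{-t}U_i\pi(a_t)$,
$$y''+ny'-\Omega y=e^{-t}\sum_i\pi(\partial_i\mathcal N_\infty)\pi(a_t)V_i\v .$$
Bounded functions of $\Omega$ commute with all derivatives, so we may solve this equation by spectral calculus in each Sobolev norm.

Where $-\Omega>\frac14(n-\frac14)$, the characteristic roots have real part at most $-\frac14$. The fundamental solutions are bounded by $C(1+t)e^{-t/4}$, so this part of $y$ is $O(e^{-t/5}\|\v\|_{r+2})$.

On the complementary part, which we again call $y$, the operator on the left factors as $(\partial_t+n-\L)(\partial_t+\L)$. As $n-\L\ge\frac34$, the function $y_1:=y'+\L y$ satisfies
\begin{equation}\tag{$\diamondsuit$}\label{yone}
\|y_1(t)\|_r\le Ce^{-3t/4}\Big(\|(X+\L)\v\|_r+\sum_i\|V_i\v\|_r\Big).
\end{equation}
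Define $\fB\v:=y(0)+\int_0^\infty e^{t\L}y_1(t)dt$. On bounded spectral subspaces,
$$y(t)=e^{-t\L}\fB\v-\int_t^\infty e^{(s-t)\L}y_1(s)\,ds .$$
Since $y$ is bounded, $\fB\v$ has no component where $\L<0$. This proves (i).

For (ii), $K$-invariance gives $\|W\psi\|_0^2\le C\<-\Delta\psi,\psi\>\le C\|\L^{1/2}\psi\|_0^2$. The vector $W\psi$ lies in a fixed $K$-type, and in a spectral subspace on which $\Omega$ is bounded. By Nelson's elliptic estimate \cite{Ne}, $\|W\psi\|_r\le C\|W\psi\|_0$. For the same reason $\|\L\psi\|_r\le C\|\L\psi\|_0$.

Finally, $\pi(\mathcal N_\infty)\psi-\psi$ is controlled by the vectors $U_i\psi$. So (ii) follows from \eqref{yone} and the definition of $\fB$.
\end{proof}

\subsection*{Overlap at exponentially small scales}

Let $\chi$ be as in \S0, regarded as a function on $T^1M$, and let $A\subset T^1M$ be compact.

\begin{claim}{Lemma 4.3}
There are $c_1>0$ and a sequence $L\to\infty$ with the following property. For each $L$ we can write $\chi=\sum_i\v_i$, with finitely many $\v_i\ge0$ whose supports have diameter at most $e^{-c_1L}$, so that
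$$\inf_{z,z'\in A}\int_L^{L+1}\sum_iP_t\v_i(z)\wedge P_t\v_i(z')\,dt\ \ge\ e^{-o(L)} .$$
\end{claim}

\begin{proof}
Fix $r$ so that $\|\cdot\|_r$ controls $C^1$ norms on the relevant compact sets. A smooth partition of unity at scale $e^{-c_1L}$ gives $\sum_i\|\v_i\|_{r+2}\le e^{L/10}$, if $c_1$ is small and $L$ is large.

Put $J_i:=\int\chi\cdot\v_i\circ\Phi_L\,dm$. By conservativity, $\int_0^\infty\<\chi,\chi\circ\Phi_t\>dt=\infty$. So we may take $L\to\infty$ along a sequence for which $\sum_iJ_i\ge L^{-2}$.

\step1 {\it There is a constant $C_1\ge1$ such that, with $I:=[L-C_1,L+C_1]$,}
$$J_i\le C\sup_{t\in I}P_t\v_i(z)+Ce^{-L}\Lip(\v_i)\qquad\forall\ z\in A .$$

Lift $A$ and $\mathrm{supp}\,\chi$ to compact sets in $T^1\mathbb H^{n+1}$. Since $\G$ fixes no boundary point, compactness gives a finite set $F\subset\G$ and $c>0$ such that, for any boundary points $\xi,\eta$, some $\g\in F$ has $|\g\eta-\xi|\ge c$.

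For $x$ in the lift of $\mathrm{supp}\,\chi$, choose $\g\in F$ with $|\g z^--x^+|\ge c$. There are unique $u,\tau$ for which $\g zn_ua_\tau$ is on the stable horosphere of $x$. By compactness, $u$, $\tau$ and the stable distance are bounded. The map $x\mapsto(u,\tau)$ is a submersion, uniformly in $z$, so it carries $m$, restricted to the points $x$ in question, to a measure of bounded density.

At time $L$ the stable distance is $O(e^{-L})$. Therefore
$$J_i\le C\iint_{|u|,|\tau|\le C_1}\v_i(zn_ua_{L+\tau})\,du\,d\tau+Ce^{-L}\Lip(\v_i).$$
The Gaussian density is bounded below on $[|u|\le C_1]$, and the claim follows.

\step2 {\it From one time to most times.}

All the derivatives of $t\mapsto(e^{-t\L}\fB\v_i)(z)$ are bounded by $C\|\v_i\|_{r+2}$, with one constant. By Taylor's theorem and Lemma 4.2, there is a polynomial $\mathfrak p$ of degree $k=\lceil2L/\log L\rceil$ with
$$|P_t\v_i(z)-\mathfrak p(t)|\le Ce^{-L/5}\|\v_i\|_{r+2}\qquad(t\in I).$$
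The Remez inequality states that $\sup_I|\mathfrak p|\le(4|I|/|E|)^k\sup_E|\mathfrak p|$ for measurable $E\subset I$. As $k=o(L)$, it follows from the first step that
$$P_t\v_i(z)\ge e^{-o(L)}J_i-Ce^{-L/5}\|\v_i\|_{r+2}$$
on a subset of $[L,L+1]$ of measure at least $\frac23$.

The subsets for $z$ and $z'$ intersect in measure at least $\frac13$. Summing over $i$ gives the lower bound $\frac13e^{-o(L)}L^{-2}-Ce^{-L/10}$.
\end{proof}

\section*{\S5 A common renewal process}

To each of the two flows $\sX$ in Theorem B we attach a Markov process $Z$. It is Brownian motion if $\sX$ is Brownian, and the horospherical diffusion if $\sX$ is geodesic. In either case, the shift flow $\sZ$ is a Bernoulli extension of $\sX$.

We write $m$ for the invariant measure, $P_t$ for the semigroup, $\P_z$ for the law from $z$, and $\P_m$ for the stationary path measure. Let $\chi$ be the function defining the given return function $v$, so that $m(\chi)=1$. Put
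$$k_t:=P_t\chi .$$
Let $A$ be a compact neighbourhood of $\mathrm{supp}\,\chi$, and set $\|\v\|:=\sup_A|\v|+\Lip_A(\v)$. The map $t\mapsto k_t$ is bounded and continuous in this norm.

\subsection*{The expansion of $k_t$}

In the Brownian case, let $\L:=-\k\Delta$ and let $\mathcal H_0\subset L^2(M)$ be the spectral subspace where $\L\le1$. In the geodesic case, let $\mathcal H_0$ be the $K$-invariant part of $\mathcal H_{\rm low}$. Let $\chi_0$ be the projection of $\chi$ to $\mathcal H_0$, and put
$$v_0(t):=\<e^{-t\L}\chi_0,\chi_0\>.$$
Then $v-v_0\in L^1(\R_+)$. In the geodesic case this holds because
$$\int_0^\infty|e^{-t\l(1-\l/n)}-e^{-t\l}|\,dt=\frac1{n-\l}\qquad(0<\l\le\tfrac14).$$
This is where the speed $1/n$ is used.

In both cases,
\begin{equation}\tag{$\bigstar$}\label{star}
k_t=v_0(t)+\mathcal Ee^{-t\L}\chi_0+r_t,\qquad\int_0^\infty\|r_t\|\,dt<\infty .
\end{equation}
Here $\mathcal E$ is linear, and $\mathcal E\psi$ and each of its derivatives are bounded on compact sets by $C\|\L^{1/2}\psi\|_{L^2}$ for $\psi\in\mathcal H_0$.

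In the Brownian case, take $\mathcal E\psi:=\psi-\<\psi,\chi\>$ and use the local Poincar\'e inequality and elliptic regularity. In the geodesic case, take $\mathcal E\psi:=\fB\psi-\<\psi,\chi\>$ and use Lemma 4.2.

From now on, let $\mathbf v$ be the function $v_0$ of the first process. For $p>0$, let $\beta_p$ be the convolution inverse of $\delta_0+p\mathbf v$ on $[0,\infty)$. Convolutions are in time and hats denote Laplace transforms.

\begin{claim}{Lemma 5.1}
The measure $\beta_p$ has total variation at most $2$ and total mass $0$. For both processes, $w:=p\beta_p*(k-\mathbf v)$ satisfies
$$\int_0^\infty\|w_t\|\,dt\xrightarrow[p\to0]{}0,\qquad\int_0^\infty w_t\,dt=0\ \text{ on }A .$$
\end{claim}

\begin{proof}
Consider the first process, and let $\L_p:=\L+p\<\cdot,\chi_0\>\chi_0$ on $\mathcal H_0$. Then
$$(s+\L_p)^{-1}\chi_0=\frac{(s+\L)^{-1}\chi_0}{1+p\widehat{\mathbf v}(s)}\qquad(s>0).$$
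Hence $\beta_p*(e^{-\,\cdot\,\L}\chi_0)=e^{-\,\cdot\,\L_p}\chi_0$, and
$$\beta_p=\delta_0-p\<e^{-t\L_p}\chi_0,\chi_0\>\,dt .$$
By recurrence, $\widehat{\mathbf v}(0+)=\infty$, so $\<\L_p^{-1}\chi_0,\chi_0\>=1/p$. This proves the statements about $\beta_p$. The term $r$ in \eqref{star} therefore contributes $O(p)$ to $\int\|w_t\|dt$, and has zero integral after convolution.

Let $\ell(\psi)$ be the value of $\mathcal E\psi$, or of one of its derivatives, at a point near $A$. Since $\L\le\L_p$, we have $\ell(\psi)=\<\L_p^{1/2}\psi,\eta\>$ for a vector $\eta$ of norm at most $C$. By the spectral theorem and Cauchy--Schwarz,
$$\int_0^\infty|\ell(e^{-t\L_p}\chi_0)|\,dt\le C\<\L_p^{-1}\chi_0,\chi_0\>^{1/2}=Cp^{-1/2}.$$
By Sobolev's inequality, $\|\cdot\|$ is bounded by the $L^1$ norms of finitely many derivatives near $A$. Integrating the last estimate over the point, we see that the term containing $\mathcal E$ contributes $O(p^{1/2})$.

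The Laplace transform of this contribution is at most
$$\frac{Cp\,\widehat{\mathbf v}(s)^{1/2}}{1+p\widehat{\mathbf v}(s)}\xrightarrow[s\to0]{}0,$$
so its integral vanishes.

For the second process, define $w'$ using its own function $v_0$ in place of $\mathbf v$. The lemma holds for $w'$ by the above. By hypothesis $v_0-\mathbf v\in L^1$, so $j:=p\beta_p*(v_0-\mathbf v)$ has $L^1$ norm $O(p)$ and integral $0$. Now use $w=j+(\delta_0+j)*w'$.
\end{proof}

\subsection*{The lifetime distribution}

To treat both processes at once, regard $k_t$ as one function on the disjoint union of the two state spaces. Until further notice, infima and norms refer to both sets $A$.

Define
$$\Theta(\v):=\frac{\big((\inf_A\v)^+\big)^2}{\|\v\|},\qquad\Theta(0):=0 .$$
This functional is positively homogeneous and $3$-Lipschitz. By Picard iteration, the Volterra equation
\begin{equation}\tag{$\heartsuit$}\label{volt}
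f(t)=p\,\Theta(\rho_t),\qquad\rho_t:=k_t-\int_0^tf(s)k_{t-s}\,ds
\end{equation}
has a unique continuous solution $f\ge0$.

On $A$, set $q_t:=f(t)/\rho_t$ if $f(t)>0$, and $q_t:=0$ otherwise. Put $h_t:=q_t\chi$, extended by zero. The choice of $\Theta$ gives
$$0\le q_t\le p,\qquad\Lip_A(q_t)\le p .$$
So $h_t\le p\chi$, and the functions $h_t$ are uniformly Lipschitz.

Since $f(t)\chi=h_t\rho_t$, equation \eqref{volt} reads $\rho_t=P_t\chi-\int_0^tP_{t-s}(h_s\rho_s)ds$. By the Feynman--Kac formula,
\begin{equation}\tag{FK}\label{FK}
\rho_t(z)=\E_z\Big[\chi(Z_t)\exp\Big(-\int_0^th_{t-s}(Z_s)\,ds\Big)\Big]\ge0 .
\end{equation}
Let $b$ be the larger of the two values of $\sup\chi$.

\begin{claim}{Lemma 5.2}
For all sufficiently small $p$:

{\rm(i)} $f$ is a probability density;

{\rm(ii)} there is a constant $\bar\rho\in(0,\frac5{3p})$, the same for both processes, such that $\int_0^\infty\rho_t\,dt=\bar\rho$ almost everywhere;

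{\rm(iii)} $q_t\ge e^{-3pbt}$ on $A$ for all large $t$.
\end{claim}

\begin{proof}
Define the scalar function $g$ by
$$(\delta_0-f)*(\delta_0+p\mathbf v)=\delta_0+g .$$
Then $\delta_0-f=(\delta_0+g)*\beta_p$, and
\begin{equation}\tag{$\spadesuit$}\label{prho}
p\rho=(g+f)+(\delta_0+g)*w .
\end{equation}
If $\v\ge0$ and $c$ is a constant, then $|\Theta(\v)-c|\le4\|\v-c\|$. Apply this with $\v=p\rho_t$ and $c=g(t)+f(t)$ to get
$$|g(t)|\le4\big\|((\delta_0+g)*w)_t\big\| .$$
Choose $p$ so that $\int\|w_t\|dt<\frac1{10}$. Then $\int_0^T|g|\le\frac25(1+\int_0^T|g|)$ for every $T$, whence $\int|g|\le\frac23$, with strict inequality by the strict choice of $p$. As $\beta_p$ has total mass $0$, so has $\delta_0-f$. This proves (i).

Integrating \eqref{prho} shows that $\bar\rho(z):=\int_0^\infty\rho_t(z)dt$ equals $(1+\int g)/p$ on both sets $A$. Next,
$$\rho_{s+t}=P_t\rho_s-\int_0^tf(s+u)k_{t-u}\,du .$$
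Integrating in $s$ and using (i) gives $P_t\bar\rho=\bar\rho$. A nonnegative invariant function of a conservative, ergodic Markov process is constant almost everywhere. This proves (ii).

For (iii), let $\underline k(t):=\inf_Ak_t$. By the Markov property,
$$\underline k(s+t)\ge\underline k(s)\,\underline k(t)/b .$$
Also $k=\rho+f*k$, and $\rho\ge f/p$ on $A$, so that $\underline k\ge p^{-1}\sum_{j\ge1}f^{*j}$. Thus $\underline k$ is continuous, positive for large $t$, and not integrable. By Fekete's lemma, $\underline k(t)=e^{-o(t)}$.

By \eqref{FK}, $\inf_A\rho_t\ge e^{-pbt}\underline k(t)$. Since $\|\rho_t\|$ is bounded, (iii) follows.
\end{proof}

Fix $p$ as in Lemma 5.2. If either flow is geodesic, require also that $p<c_1/(500b)$ for the corresponding constants $c_1$ of Lemma 4.3. These constants do not depend on $p$.

Let $\sR$ be the {\it renewal flow}: the suspension of the independent sequence of lifetimes with density $f$, the base being given measure $1/\bar\rho$.

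\subsection*{The marked process}

We now consider either one of the two processes. Starting at $z\in A$, choose a lifetime $\ell$ with density $f$. Then choose a path on $[0,\ell]$ with the {\it tied-down law}
$$\frac{\chi(Z_\ell)}{\rho_\ell(z)}\exp\Big(-\int_0^\ell h_{\ell-s}(Z_s)\,ds\Big)\,d\P_z ,$$
which is a probability by \eqref{FK}. Place a {\it mark} at time $\ell$, and repeat from $Z_\ell\in A$.

Let $Q_z$ be the resulting law, with marks $0=t_0<t_1<\dots$ and states $z_i:=Z_{t_i}$. Whatever $z$ is, the lifetimes $t_i-t_{i-1}$ are independent with density $f$.

Write $\tau(s)$ for the time from $s$ to the next mark. On the first $N$ lifetimes, $Q_z$ has density
\begin{equation}\tag{W}\label{W}
W=q_{t_1}(z)\,\chi(Z_{t_N})\cdot\prod_{i=1}^{N-1}h_{\tau(t_i)}(Z_{t_i})\,\exp\Big(-\int_0^{t_N}h_{\tau(s)}(Z_s)\,ds\Big)
\end{equation}
with respect to $d\P_z\,dt_1\cdots dt_N$.

The product and exponential in \eqref{W} have a simple meaning. Given the path and a mark at time $T$, generate earlier marks {\it backwards}, at rate $h_{\tau(s)}(Z_s)$ at time $s$. With $T=t_N$, these factors are the density for the marks in $(0,T)$ to be exactly $t_1,\dots,t_{N-1}$.

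Integrate \eqref{W} against $\nu:=\chi m$. The factor $\chi(z)q_{t_1}(z)$ becomes $h_{t_1}(z)$. Shifting $t_N$ to the origin, we obtain the law of a path distributed as $\chi(Z_0)\,d\P_m$, together with $N$ marks generated backwards from $0$. The total mass is $1$, so the backward generation never stops, and $\nu$ is stationary for the chain $(z_i)$.

Let $\widetilde\sZ$ be the suspension flow of the two-sided stationary marked process, the base having measure $1/\bar\rho$. It extends $\sR$.

By \eqref{FK}, the joint law in $\widetilde\sZ$ of $(Z_s)_{s\le0}$ and $\tau=\tau(0)$ is
$$\bar\rho^{\,-1}\rho_\tau(Z_0)\,d\P_m\,d\tau .$$
By Lemma 5.2(ii) and stationarity, $\widetilde\sZ$ also extends $\sZ$. By the Markov property at marks, given the whole path and the marks after any time, the earlier marks are generated backwards as above.

\section*{\S6 Proof of Theorem B}

\subsection*{The path given the marks}

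In the geodesic case, two copies of $Z$ cannot be made to coalesce, because a small displacement along the flow persists. We show instead that the copies can be brought close together much faster than such a displacement makes their marks disagree.

Call a coupling of $Q_z$ and $Q_{z'}$ {\it synchronous} if the two processes have the same marks. Since the law of the marks does not depend on the starting point, we have:

\smallskip\noindent
{\it any sub-probability coupling with equal marks, whose marginals are dominated by $Q_z$ and $Q_{z'}$, extends to a synchronous coupling.}
\smallskip

Indeed, the two remainders give the marks the same law, and can be coupled independently over it.

Let $A^+$ be the closed $1$-neighbourhood of $A$. For $H\ge1$, let $\s$ be the time at which the occupation time of $A^+$ by $Z$ reaches $H$.

\begin{claim}{Lemma 6.1}
Let $Z$ be the horospherical diffusion. For small $\e$, for $z,z'\in A$ with $d(z,z')\le\e$, and for $N\ge1$, there is a synchronous coupling under which
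$$\mathrm{Prob}\big(d(z_i,z_i')>\e^{1/4}\ \text{for some}\ 0<i<N\big)\le Q_z(t_N>\s)+CH^2\e^{1/4}.$$
\end{claim}

\begin{proof}
Let $\P$ be the coupling of Lemma 4.1. Let $\s'$ be the time at which the occupation time of $A$ by $Z'$ reaches $2H$, and put
$$D:=\int_0^{\s\wedge\s'}\big(1_{A^+}(Z_s)+1_A(Z_s')\big)\big(1\wedge d(Z_s,Z'_s)\big)\,ds .$$
By Lemma 4.1 and \eqref{indep}, $\E D\le CH\e^{1/2}$. If $\s'<\s$, then $D\ge H$. So $\P(\s'<\s)\le C\e^{1/2}$.

Let $W,W'$ be the densities \eqref{W} of the two paths, and write $d\mathbf t=dt_1\cdots dt_N$. For every path,
$$\int_{[t_N\le\s]}W\,d\mathbf t\le p\int_0^\s\chi(Z_T)\,dT\le CH .$$

Fix $T\le\s\wedge\s'$, and generate marks backwards from $T$ on both paths using the same Poisson points. The marks in $(0,T)$ agree except with probability
$$\int_0^T\sup_\tau|h_\tau(Z_s)-h_\tau(Z'_s)|\,ds\le CD .$$
As $q_t$ and $\chi$ are uniformly Lipschitz, it follows that
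$$\int_{[t_N\le\s\wedge\s']}|W-W'|\,d\mathbf t\le C(H\e+HD).$$
Also, since $h\le p\chi$, the probability that a mark of $Z$ in $(0,T)$ falls at a time when $d(Z_s,Z'_s)>\e^{1/4}$ is at most $CD\e^{-1/4}$.

Now restrict $(W\wedge W')\,d\P\,d\mathbf t$ to the set where $t_N\le\s\wedge\s'$ and $d(z_i,z_i')\le\e^{1/4}$ for all $0<i<N$. By the above estimates, its mass is at least
$$Q_z(t_N\le\s)-CH\,\P(\s'<\s)-CH\e-CH\e^{-1/4}\,\E D .$$
This is at least $Q_z(t_N\le\s)-CH^2\e^{1/4}$. Extend it to a synchronous coupling.
\end{proof}

\begin{claim}{Proposition 6.2}
The extension $\widetilde\sZ\to\sR$ is Bernoulli.
\end{claim}

\begin{proof}
Given the states $z_i$ and the marks, the pieces of path between marks are independent. So it suffices to prove that the chain $(z_i)$ is relatively Bernoulli over the lifetimes.

\step1 {\it For each $\eta>0$ there is $N$ such that, for any joint law of $(z_0,z_0')$ with both marginals $\nu$, there are synchronous couplings of $Q_{z_0}$ and $Q_{z_0'}$ with}
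$$\E\,\#\{1\le i\le N:\ d(z_i,z_i')>\eta\}<\eta N .$$

By Lemma 5.2(iii), for large $L$ and any $z\in A$, the law of $(t_1,z_1)$ under $Q_z$ dominates
$$e^{-4pb\ell}\,\chi(y)P_\ell(z,dy)\,d\ell\qquad(\ell\in[L,L+1]).$$

In the Brownian case, the heat kernel is positive and continuous. So at each step, a synchronous coupling achieves $z_i=z_i'$ with probability bounded below. From then on the copies can be kept equal, and the claim follows.

In the geodesic case, take $L$ large in the sequence of Lemma 4.3, and set
$$\e:=e^{-c_1L},\qquad N:=\lceil\e^{-1/50}\rceil,\qquad H:=\e^{-1/25}.$$
By Lemma 4.3 and the choice of $p$, from any pair of states there is a synchronous coupling of one step which brings the states within $\e$ with probability at least
$$e^{-4pbL-o(L)}\ge\e^{1/100}.$$
Repeat this until it succeeds, at step $J$ say. Then $\E J\le\e^{-1/100}=o(N)$. From step $J$ onwards, use Lemma 6.1.

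The first copy is stationary, and spends expected time $\bar\rho\,m(A^+)$ in $A^+$ per lifetime. By Markov's inequality, applied to its first $2N$ lifetimes,
$$\E\big[Q_{z_J}(t_N>\s);\,J\le N\big]\le CN/H\longrightarrow0 .$$
As $H^2\e^{1/4}\to0$ too, the claim follows.

\step2 {\it Relative very weak Bernoullicity.}

Given all the lifetimes and $(z_i)_{i\le0}$, the law of $(z_i)_{i\ge1}$ is that of $Q_{z_0}$ conditioned on the future lifetimes. These lifetimes are independent of $z_0$ and the past.

Take $z_0,z_0'$ conditionally independent given the past lifetimes, and disintegrate the couplings of the first step over the future lifetimes. This shows that each finite partition of $A$ with $\nu$-null boundaries generates a process which is very weak Bernoulli relative to the lifetimes.

In particular, invariant sets are measurable with respect to the lifetimes, so the chain is ergodic. Thouvenot's theorem (ii) now applies.
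\end{proof}

\subsection*{The marks given the path}

\begin{claim}{Proposition 6.3}
The extension $\widetilde\sZ\to\sZ$ is Bernoulli.
\end{claim}

\begin{proof}
Attach to each mark $s$ an independent height, uniform in $[0,h_{\tau(s)}(Z_s)]$. Add an independent unit Poisson process on the region of $\R\times\R_+$ above the graph of $s\mapsto h_{\tau(s)}(Z_s)$. Let $\Pi$ be the union of these two sets of points.

The resulting flow is a Bernoulli extension of $\widetilde\sZ$. By Proposition 6.2, it is conservative and ergodic.

Given the path, the compensator of $\Pi$ in reversed time is Lebesgue measure. So $\Pi$ is a unit Poisson process independent of the path; this is the usual Poisson embedding (see \cite{BM}). The pair $(Z,\Pi)$ is therefore a copy of $\sZ^\sharp$, and it remains to show that it determines the marks.

Call $(s,y)\in\Pi$ a {\it candidate} if $y\le p\chi(Z_s)$. Every mark comes from a candidate. Candidates have intensity $p\,m(\chi)=p$, while marks have intensity $1/\bar\rho>\frac35p$. By Hopf's ratio ergodic theorem, the proportion of candidates in $[0,T]$ which are marks converges almost everywhere to a limit greater than $\frac12$.

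Hence two conditionally independent samples of the marks, given $(Z,\Pi)$, have arbitrarily late marks in common. But any one mark, together with $(Z,\Pi)$, determines all earlier marks. So the two samples coincide, and the marks are a function of $(Z,\Pi)$.
\end{proof}

\subsection*{Proof of Theorem B: conclusion}

For $i=1,2$ we have Bernoulli extensions
$$\sX_i\longleftarrow\sZ_i\longleftarrow\widetilde\sZ_i\longrightarrow\sR ,$$
with the same renewal flow $\sR$. By Proposition 3.1 and \eqref{sharp},
$$\sX_i\cong\sX_i^\sharp\cong\sZ_i^\sharp\cong\widetilde\sZ_i^{\,\sharp}\cong\sR^\sharp .$$
Finally, $\sR^\sharp$ is the suspension of a Bernoulli shift under a ceiling which depends on one coordinate. \qed

\end{document}
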